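\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fb}{\mathfrak{b}}

\title[Series with multiplicative coefficients]{The irrationality of power series with multiplicative coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an integer-valued multiplicative function of divisor-like growth which is non-zero at sufficiently many primes. We prove that $\sum f(n)b^{-n}$ is irrational for every integer $b\geq 2$, unless $f$ is periodic. The same holds in Pisot bases and $p$-adically. These are cases of a Hasse principle over number fields in which multiplicativity takes the place of a differential equation. We also prove that the numbers $\sum \omega(n)^k\tau(n)^l b^{-n}$, $k,l\geq 0$, are linearly independent over $\Q$.
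\end{abstract}

\maketitle

\section{Introduction}

Let $\tau(n)$ be the number of divisors of $n$, and let $\omega(n)$ and $\Omega(n)$ count the prime factors of $n$ without and with multiplicity. Erd\H{o}s \cite{Erd1948} proved in 1948 that $\sum \tau(n)b^{-n}$ is irrational for every integer $b\geq 2$, and he later asked the same question for other arithmetic functions \cite{Erd1988}. His method goes back to Chowla \cite{Cho1947} and has been refined several times \cite{DST2020,DT2019,Van2013}. It uses congruences to make many consecutive coefficients divisible by high powers of $b$, so it gives no information about a series such as $\sum 3^{\omega(n)}2^{-n}$. The irrationality of $\sum\omega(n)2^{-n}$, where this divisibility is also unavailable, was proved only recently: by Pratt \cite{Pra2024} under a prime tuples conjecture, and then unconditionally by Tao and Ter\"av\"ainen \cite{TT2025}.

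We treat a general multiplicative function. Call a multiplicative function $f:\N\to\Z$ \emph{admissible} if there is a constant $C\geq 1$ such that, as $n,y\to\infty$,
\begin{align}
|f(n)|&\leq C^{\Omega(n)}\exp\Big(o\Big(\frac{\log n}{\log\log n}\Big)\Big),\label{eq:growth}\\
|\{p\leq y: f(p)\neq 0\}|&\gg \frac{y}{(\log y)^C}.\label{eq:support}
\end{align}
For example, $f$ is admissible if it is bounded by a power of $\tau$ and is non-zero at a positive proportion of the primes. No regularity of the values $f(p)$ is required.

\begin{theorem}\label{thm:main}
Let $f$ be admissible, and let $b$ be an integer with $|b|\geq 2$. Then
\begin{align*}
\sum_{n\geq 1}\frac{f(n)}{b^n}
\end{align*}
is rational if and only if $f$ is periodic.
\end{theorem}

The multiplicative functions whose generating \emph{function} is rational or algebraic have been classified (see \cite{Sar1978,BBC2012}). Theorem \ref{thm:main} says that, for admissible $f$, a single rational \emph{value} at a point $1/b$ already forces the function to be rational.

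In his paper on the Erd\H{o}s--Kac series $\sum\sigma_4(n)/n!$, Pratt \cite{Pra2023} proposed viewing Erd\H{o}s's questions as problems about $E$- and $G$-functions for which no differential equation is available. Our general result fits this viewpoint. Let $K$ be a number field with ring of integers $\cO$, let $a:\N\to\cO$ have polynomial growth in every embedding, and let $\alpha,\beta\in K$. We say that
\begin{align}\label{eq:global}
\sum_{n\geq 1}a(n)\alpha^n=\beta
\end{align}
holds \emph{globally} if it holds in the completion $K_v$ for every place $v$ with $|\alpha|_v<1$. For $G$-functions satisfying a differential equation, Bombieri's Hasse principle \cite{Bom1981} confines non-trivial global relations of a given degree to points of bounded height. For the relation \eqref{eq:global}, multiplicativity can replace the differential equation, and no lower bound on the height is needed.

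Call $\alpha\in K^\times$ \emph{hyperbolic} if none of its conjugates has modulus one. A multiplicative function $f:\N\to\cO$ is admissible if \eqref{eq:support} holds and \eqref{eq:growth} holds in every complex embedding.

\begin{theorem}\label{thm:global}
Let $f:\N\to\cO$ be admissible and not periodic, and let $\alpha\in K$ be hyperbolic. Then there is no $\beta\in K$ for which $\sum f(n)\alpha^n=\beta$ holds globally.
\end{theorem}

When only one place satisfies $|\alpha|_v<1$, the theorem says that the sum at that place lies outside $K$. This is the case for $\alpha=1/b$, which gives Theorem \ref{thm:main} (a periodic $f$ obviously has a rational sum). Here are some further consequences.

\begin{corollary}\label{cor:examples}
Let $\theta$ be a Pisot number, for instance an integer $\geq 2$.
\begin{enumerate}
\item If $f:\N\to\Z$ is admissible and not periodic, then $\sum f(n)\theta^{-n}\notin\Q(\theta)$, and $\sum f(n)p^n\in\Q_p$ is irrational for every prime $p$.
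\item If $g:\N\to\Z$ is multiplicative with infinite support, and $0\leq g(n)\leq C^{\Omega(n)}$, then $\sum g(n)/(\theta^n-1)\notin\Q(\theta)$.
\end{enumerate}
\end{corollary}

For (1), take $\alpha=1/\theta$ or $\alpha=p$. For (2), apply (1) to $f(n)=\sum_{d\mid n}g(d)$, which is positive, unbounded, and at most $(2C)^{\Omega(n)}$. Erd\H{o}s \cite{Erd1988} asked whether $\sum_{n\in A}1/(2^n-1)$ is irrational for every infinite set $A$. By (2), the answer is yes whenever the indicator function of $A$ is multiplicative.

The method also gives linear independence.

\begin{theorem}\label{thm:omega tau}
Let $G\in\cO[U,V]$ be non-constant, let $a(n)=G(\omega(n),\tau(n))$, and let $\alpha\in K$ be hyperbolic. Then \eqref{eq:global} does not hold globally for any $\beta\in K$. In particular, for every Pisot number $\theta$ the numbers
\begin{align*}
\sum_{n\geq 1}\frac{\omega(n)^k\tau(n)^l}{\theta^n},\qquad k,l\geq 0,
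\end{align*}
are linearly independent over $\Q(\theta)$.
\end{theorem}

The cases $G=V$ and $G=U$ contain the theorems of Erd\H{o}s and of Tao and Ter\"av\"ainen. The proof in \cite{TT2025} depends on quantitative correlation estimates for multiplicative functions, whereas our proof of Theorem \ref{thm:omega tau} is elementary.

From \cite{TT2025} we take the idea of combining dilates of an integrality relation so that its initial terms cancel, as well as the use of two-point correlations, which we need in qualitative form in one case of Theorem \ref{thm:global}. The factorization $N+j=j(N/j+1)$ near a highly divisible $N$ is familiar from conditional arguments such as \cite{Pra2024}. Our main step is to replace the explicit alternating sums of \cite{TT2025} by a combination found with the pigeonhole principle, over a set of dilations which grows only by a bounded factor when multiplied by $\{1,\ldots,J\}$. This gains a factor $e^{-cJ}$ using integers of size $e^{O(J\log J)}$, and is the source of condition \eqref{eq:growth}. Functions of polynomial growth are out of range. In particular, we do not settle Erd\H{o}s's problem on $\sum\varphi(n)2^{-n}$, and we prove nothing about transcendence.

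Section \ref{sec:notation} contains notation and standard tools. In section \ref{sec:outline} we deduce Theorem \ref{thm:global} from a series of propositions, and say where each of them is proved.

\section{Notation and background}\label{sec:notation}

The letters $p$ and $\ell$ denote primes, and $v_p$ is the $p$-adic valuation. An integer is $J$-smooth if it has no prime factor $>J$. A set of primes is \emph{thin} if it has $O(y^{1/2})$ elements up to $y$. The integer $J$ is always sufficiently large, and $o(\cdot)$ refers to $J\to\infty$ unless we say otherwise. Implied constants may depend on $K,\alpha,\beta$ and the arithmetic functions under study.

Let $D=[K:\Q]$ and $K_\infty=\prod_{v\mid\infty}K_v$, so that $\cO$ is a lattice in $K_\infty\cong\mathbb{R}^D$. For $z\in K_\infty$ we write $|z|_v$ for the ordinary modulus of its $v$-component, and $\|z\|=\max_{v\mid\infty}|z|_v$. Taking the norm to $\Q$ shows that
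\begin{align}\label{eq:liouville}
\|z\|\geq 1,\qquad |z|_v\geq\|z\|^{-D}\qquad(0\neq z\in\cO,\ v\mid\infty).
\end{align}

If $f$ is admissible then $\|f(n)\|\leq n^{C_1}$ for some constant $C_1\geq 1$, and
\begin{align}\label{eq:growth J}
\|f(n)\|\leq C^{\Omega(n)}e^{o(J)}\qquad\text{uniformly for }n\leq e^{O(J\log J)}.
\end{align}
We use the following standard estimate to control $\Omega$.

\begin{lemma}[Few prime factors]\label{lem:Omega}
Let $X\geq 3$, and let $Q,r,k$ be integers with $1\leq Q\leq X$, $|r|\leq X$ and $k\geq 1$. The number of $n\in(X,2X]$ with $\Omega(Qn+r)\geq\Omega((Q,r))+3k$ is
\begin{align*}
\ll (2/3)^kX(\log X)^{3/2}.
\end{align*}
\end{lemma}
\begin{proof}
For such $n$, the positive integer $(Qn+r)/(Q,r)\leq X^3$ has at least $3k$ prime factors. The product $d$ of the $k$ smallest is at most $X$. Each $d$ confines $n$ to at most one class modulo $d$, so the count is at most
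\begin{align*}
\sum_{\substack{d\leq X\\ \Omega(d)=k}}\frac{2X}{d}\leq 2X(2/3)^k\prod_{p\leq X}\Big(1-\frac{3}{2p}\Big)^{-1}.
\end{align*}
Now apply Mertens' theorem.
\end{proof}

The large sieve \cite[Theorem 7.13]{IK2004} gives, for any set $\cB$ of integers in $[1,N]$,
\begin{align}\label{eq:large sieve}
\sum_{d\leq N^{1/2}}\ \sum_{\substack{\chi\bmod d\\ \chi\text{ primitive}}}\Big|\sum_{n\in\cB}\chi(n)\Big|^2\leq 2N|\cB|.
\end{align}

The only deep result we use is the following case of Tao's logarithmically averaged Elliott theorem.

\begin{lemma}[Two-point correlations]\label{lem:Tao}
Let $g:\N\to\mathbb{C}$ be completely multiplicative, with values in a finite group of roots of unity. Assume $\sum_{g(p)\neq\chi(p)}1/p=\infty$ for every Dirichlet character $\chi$. If $Q_1,Q_2,r_1,r_2$ are positive integers with $Q_1r_2\neq Q_2r_1$, then as $X\to\infty$
\begin{align*}
\sum_{n\leq X}\frac{g(Q_1n+r_1)\overline{g(Q_2n+r_2)}}{n}=o(\log X).
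\end{align*}
\end{lemma}
\begin{proof}
Write $\mathbb{D}(g_1,g_2;X)^2=\sum_{p\leq X}(1-\mathrm{Re}\,g_1(p)\overline{g_2(p)})/p$. By \cite[Corollary 1.5]{Tao2016} the conclusion holds provided $\inf_{|t|\leq AX}\mathbb{D}(g,\chi(n)n^{it};X)\to\infty$ for every $\chi$ and every $A\geq 1$.

Suppose instead that this distance is bounded along a sequence $X\to\infty$, with $t=t(X)$. Choose $k\geq 1$ with $g^k=1$ and $\chi^k$ principal. The triangle inequality gives $\mathbb{D}(1,n^{ikt};X)\ll 1$, that is, $|\zeta(1+1/\log X+ikt)|\gg\log X$. As $|u|\to\infty$ we have $\zeta(\sigma+iu)=o(\log|u|)$ uniformly for $\sigma\geq 1$ \cite[Theorem 5.16]{Tit1986}, so this forces $|t|\ll 1/\log X$. Hence $\mathbb{D}(g,\chi;X)\ll 1$ along the sequence, contrary to the hypothesis.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

For the rest of the paper $\alpha$ is hyperbolic, $a:\N\to\cO$ has polynomial growth, and we assume that \eqref{eq:global} holds globally. Extend $a$ to $\Z$ by setting $a(0)=-\beta$ and $a(n)=0$ for $n<0$. Fix $q\in\N$ with $q\beta\in\cO$. For $h\in\Z$ let $w_h\in K_\infty$ have $v$-component
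\begin{align*}
\begin{cases}
q\alpha^h,&|\alpha|_v<1\text{ and }h\geq 1,\\
-q\alpha^h,&|\alpha|_v>1\text{ and }h\leq 0,\\
0,&\text{otherwise}.
\end{cases}
\end{align*}
Let $\rho>0$ and $R$ be the least and greatest of the numbers $|\log|\alpha|_v|$, $v\mid\infty$. For each $v\mid\infty$ there is a sign $\varepsilon_v$ such that
\begin{align}\label{eq:w bounds}
\|w_h\|\leq qe^{-\rho|h|}\quad(h\in\Z),\qquad |w_{\varepsilon_vh}|_v\geq e^{-Rh}\quad(h\geq 1).
\end{align}
In the setting of Theorem \ref{thm:main}, $w_h$ is simply $qb^{-h}$ for $h\geq 1$ and $0$ otherwise.

\begin{proposition}[A global relation implies integrality]\label{prop:integral}
For every $n\in\Z$ we have
\begin{align*}
t(n):=\sum_{h\in\Z}w_ha(n+h)\in\cO,\qquad t(n-1)=\alpha\big(t(n)+qa(n)\big).
\end{align*}
\end{proposition}
\begin{proof}
Consider the element $t_n=-q\sum_{m\leq n}a(m)\alpha^{m-n}$ of $K$, which satisfies the stated recurrence. At every place with $|\alpha|_v<1$, \eqref{eq:global} gives the second expression $t_n=q\sum_{m>n}a(m)\alpha^{m-n}$. At each finite place, one of the two expressions shows $|t_n|_v\leq 1$. At each infinite place, one of them shows that $t_n$ agrees with $t(n)$.
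\end{proof}

The next proposition is a form of the Chowla--Erd\H{o}s gap argument.

\begin{proposition}[No isolated terms]\label{prop:isolated}
Let $u(h)=a(n+h)$ or $u(h)=a(n+h)-a(n'+h)$, for some integers $n,n'$. Suppose that $u(h)=0$ for $0<|h|\leq 2J$, that $\|u(0)\|\leq e^{\rho J/2}$, and that $\|u(h)\|\leq e^{\rho|h|/4}$ for $|h|>2J$. Then $u(0)=0$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:integral}, the numbers $T(i)=\sum_hw_{h-i}u(h)$ lie in $\cO$ and satisfy $T(i-1)=\alpha(T(i)+qu(i))$. We have
\begin{align*}
\|T(\pm J)\|\leq qe^{-\rho J/2}+q\sum_{|h|>2J}e^{-\rho|h|/4}<1,
\end{align*}
so $T(\pm J)=0$. The recurrence gives $T(0)=T(-1)=0$, and then $u(0)=0$.
\end{proof}

In general we cannot arrange for the neighbors of a term to vanish. We cancel them instead against their counterparts near other integers, using the following set of dilations. Put $P=\prod_{p\leq J}p$.

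\begin{lemma}[A set of dilations]\label{lem:simplex}
There are a finite non-empty set $\cS$ of positive integers and a $J$-smooth positive integer $W$ with the following properties. If $\cX=\{sj:s\in\cS,\ j\in\Z,\ |j|\leq J\}$, then $Px\mid W$ for every non-zero $x\in\cX$, and
\begin{align*}
|\cX|\ll|\cS|\leq e^{O(J/\log J)},\qquad \max\cS\leq e^{O(J)},\qquad W\leq e^{O(J\log J)}.
\end{align*}
\end{lemma}

For $s\in\cS$ and $0\neq x\in\cX$ define the linear polynomials
\begin{align*}
L_0(n)=Pn+1,\qquad L_x(n)=\frac{WL_0(n)+x}{|x|},\qquad N_s(n)=\frac{WL_0(n)}{s}.
\end{align*}
No two of the $L_x$, $x\in\cX$, are proportional. For $n\geq 0$ each $L_x(n)$ is a positive integer congruent to $\pm1$ modulo $P$, so it has no prime factor $\leq J$. Since $P\mid W/s$, every prime dividing $PW/s$ and $N_s(n)+j$ divides $j$. Also $(W/s,N_s(n)+j)\mid j$, and therefore
\begin{align}\label{eq:gcd}
(PW/s,\,N_s(n)+j)\mid j^2.
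\end{align}
We call $n\geq 1$ \emph{tame} if
\begin{align*}
\|a(N_s(n)+j)\|\leq e^{\rho|j|/4}\qquad\text{whenever }s\in\cS,\ j\in\Z,\ sj\notin\cX.
\end{align*}
All the $j$ in this condition satisfy $|j|>J$. Put $\kappa=\rho/(8R)\leq 1/8$.

\begin{proposition}[A small linear form]\label{prop:small form}
Suppose there are finitely many functions $f_i,g_i:\N\to\cO$ of polynomial growth such that
\begin{align}\label{eq:finite rank}
a(jm)=\sum_ig_i(j)f_i(m)\qquad(j,m\geq 1,\ (j,m)=1).
\end{align}
Then there is a constant $c\in(0,\rho/4)$ such that, for every large $J$, there exist $\eta_{x,i}\in K_\infty$ $(x\in\cX)$ with the following properties.
\begin{enumerate}
\item[(i)] $\|\eta_{x,i}\|\leq e^{-cJ}$ for all $x,i$.
\item[(ii)] Put $\Lambda(n)=\sum_{x\in\cX}\sum_i\eta_{x,i}f_i(L_x(n))$. If $n$ is tame, then either $\|\Lambda(n)\|\leq e^{-\rho J/2}$ or $\|\Lambda(n)\|\geq 1/2$.
\item[(iii)] For every prime $p\in(\kappa J,2\kappa J]$ and every $v\mid\infty$, there are a non-zero $x_0\in\cX$ and $\gamma\in K_\infty$ such that, for all $i$,
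\begin{align*}
\|\gamma\|\leq e^{-cJ},\qquad|\gamma|_v\geq e^{-\rho J/4},\qquad\|\eta_{x_0,i}-\gamma g_i(p)\|\leq e^{-\rho J/2}.
\end{align*}
\end{enumerate}
\end{proposition}

In the next four propositions $a=f$ is admissible. Let $\cZ$ be the set of primes with $f(p)=0$, and let $\mathcal{E}\supseteq\cZ$ be the set of primes at which $f(p)$ is not a root of unity. Each proposition may use those before it.

\begin{proposition}[Few zeros]\label{prop:zeros}
The set $\cZ$ is thin.
\end{proposition}

For multiplicative $f$ we apply Proposition \ref{prop:small form} with the single pair $f_1=g_1=f$, and drop the index $i$. By Proposition \ref{prop:zeros} we may choose $p$ in (iii) with $f(p)\neq 0$, and then $|f(p)|_v\geq J^{-O(1)}$ by \eqref{eq:liouville}. So for each $v\mid\infty$ there is a non-zero $x_0\in\cX$ with
\begin{align}\label{eq:eta lower}
|\eta_{x_0}|_v\geq e^{-\rho J/3}.
\end{align}
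If $f$ is large at many primes, we can make the term $x_0$ dominate $\Lambda(n)$ while $\Lambda(n)$ stays small, in violation of (ii). This gives the following.

\begin{proposition}[Few large values]\label{prop:large}
The set $\mathcal{E}$ is thin.
\end{proposition}

Once $\mathcal{E}$ is thin we can fix $J$ and let $n\to\infty$. Then (ii) is an approximate linear relation among the sequences $f(L_x(n))$, which we compare with Lemma \ref{lem:Tao}. Fix an embedding $K\subset\mathbb{C}$.

\begin{proposition}[Closeness to a character]\label{prop:character}
There is a Dirichlet character $\chi$ with $\sum_{f(p)\neq\chi(p)}1/p<\infty$.
\end{proposition}

Let $k$ be the modulus of $\chi$, and write $\chi=\prod_p\chi_p$ with $\chi_p$ a character modulo $p^{v_p(k)}$. Put $\psi_p(n)=\chi_p(n/p^{v_p(n)})$ and $\psi=\prod_p\psi_p$. The function $\psi$ is completely multiplicative, has modulus one, and agrees with $\chi$ at primes not dividing $k$. For $n\geq 1$ we have
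\begin{align}\label{eq:local factors}
f(n)=\prod_pF_p(n),\qquad F_p(n):=\psi_p(n)\frac{f(p^{v_p(n)})}{\psi(p^{v_p(n)})}.
\end{align}
Directly from the definition,
\begin{align}\label{eq:locally constant}
F_p(n)=F_p(n')\qquad\text{if }v_p(n-n')>v_p(n)+v_p(k).
\end{align}

\begin{proposition}[The local factors]\label{prop:local}
Each $F_p$ is constant on the multiples of some power of $p$, and $F_p$ is identically $1$ for all large $p$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:global} assuming Propositions \ref{prop:zeros}--\ref{prop:local}]
Suppose the relation holds globally for some $\beta$. By Proposition \ref{prop:local} and \eqref{eq:locally constant} every $F_p$ is periodic, and only finitely many of them differ from $1$. By \eqref{eq:local factors}, $f$ is periodic, which is a contradiction.
\end{proof}

We prove Lemma \ref{lem:simplex} and Proposition \ref{prop:small form} in section \ref{sec:simplex}, and Proposition \ref{prop:zeros} in section \ref{sec:zeros}. Section \ref{sec:dominant} contains the proofs of Proposition \ref{prop:large} and Theorem \ref{thm:omega tau}. The last two propositions are proved in section \ref{sec:roots}.

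\section{A simplex of dilations--the proof of Proposition \ref{prop:small form}}\label{sec:simplex}

\begin{proof}[Proof of Lemma \ref{lem:simplex}]
Call a prime $p\leq J$ small if $p\leq J^{1/2}$, and large otherwise. Let $\nu$ be the number of large primes, and put $M=\lceil J^{1/2}\rceil$ and $E=\lceil\log_2(2\nu)\rceil$, where $\log_2$ is the logarithm to base $2$. Let $\cS$ consist of the integers $\prod_{p\leq J}p^{e_p}$ such that
\begin{align*}
0\leq e_p<M\ \ (p\text{ small}),\qquad 0\leq e_p<E\ \ (p\text{ large}),\qquad\sum_{p\text{ large}}e_p\leq\nu.
\end{align*}

There are $\binom{2\nu}{\nu}$ vectors of $\nu$ non-negative integers with sum at most $\nu$. Of these, $\binom{2\nu-E}{\nu}\leq 2^{-E}\binom{2\nu}{\nu}$ have a given coordinate $\geq E$. Since $\nu2^{-E}\leq 1/2$,
\begin{align*}
\frac12M^{\pi(J^{1/2})}\binom{2\nu}{\nu}\leq|\cS|\leq M^{\pi(J^{1/2})}\binom{2\nu}{\nu}\leq e^{O(J/\log J)}.
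\end{align*}
A positive integer $j\leq J$ has at most one large prime factor, counted with multiplicity, and all its exponents are at most $\log_2J$. Therefore
\begin{align*}
|\cX|\leq 1+2(M+\log_2J)^{\pi(J^{1/2})}\binom{2\nu+1}{\nu}\ll|\cS|,
\end{align*}
because $\pi(J^{1/2})\log J\ll M$ and $\binom{2\nu+1}{\nu}\leq 2\binom{2\nu}{\nu}$.

By Chebyshev's estimates, $\log s\ll MJ^{1/2}+\nu\log J\ll J$ for $s\in\cS$. Finally, take
\begin{align*}
W=\prod_{p\text{ small}}p^{M+\lceil\log_2J\rceil}\prod_{p\text{ large}}p^{E+1}.
\end{align*}
Then $Px\mid W$ for $0\neq x\in\cX$, and $\log W\ll MJ^{1/2}+EJ\ll J\log J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small form}]
We have $N_s(n)=(W/s)L_0(n)$, and $N_s(n)+j=|j|L_{sj}(n)$ whenever $0\neq sj\in\cX$. In both factorizations the first factor divides $W$, and so is coprime to the second. For integers $A_s$ $(s\in\cS)$ put
\begin{align*}
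c_{0,i}=\sum_sA_sw_0g_i(W/s),\qquad c_{x,i}=\sum_{\substack{s\in\cS,\ j\in\Z\\ sj=x}}A_sw_jg_i(|j|)\quad(0\neq x\in\cX).
\end{align*}
By \eqref{eq:finite rank},
\begin{align}\label{eq:combination}
\sum_sA_st(N_s(n))=\sum_{x\in\cX}\sum_ic_{x,i}f_i(L_x(n))+\sum_{\substack{s\in\cS,\ j\in\Z\\ sj\notin\cX}}A_sw_ja(N_s(n)+j).
\end{align}
The left side lies in $\cO$ by Proposition \ref{prop:integral}.

The vector $(c_{x,i}\bmod\cO)_{x,i}$ depends additively on $(A_s)$. By Lemma \ref{lem:simplex} it lies in a real torus of dimension at most $\lambda|\cS|$, with $\lambda\geq 1$ independent of $J$. Let
\begin{align*}
H=\lfloor e^{\rho\kappa J/2}\rfloor\leq e^{\rho J/16},\qquad c=\frac{\rho\kappa}{4\lambda}.
\end{align*}
Using a fixed $\Z$-basis of $\cO$, cut each coordinate of the torus into $\lfloor H^{1/\lambda}\rfloor$ equal arcs. This gives at most $H^{|\cS|}$ boxes, so two of the $(H+1)^{|\cS|}$ vectors in $\{0,\ldots,H\}^{\cS}$ are sent to the same box. Let $(A_s)$ be their difference. Then $(A_s)\neq 0$, $|A_s|\leq H$, and there are $\eta_{x,i}\equiv c_{x,i}\pmod{\cO}$ with $\|\eta_{x,i}\|\ll H^{-1/\lambda}$. This proves (i).

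If $n$ is tame, the last sum in \eqref{eq:combination} has norm $\ll|\cS|He^{-3\rho J/4}=o(e^{-\rho J/2})$. The $f_i$ take values in $\cO$, so $\Lambda(n)$ is within $e^{-\rho J/2}$ of an element of $\cO$. Now (ii) follows from \eqref{eq:liouville}.

For (iii), consider the $s$ with $A_s\neq 0$ for which $v_p(s)$ is greatest, and let $s_0$ be the least of them. Put $x_0=\varepsilon_vps_0$ and $\gamma=A_{s_0}w_{\varepsilon_vp}$. By \eqref{eq:w bounds},
\begin{align*}
\|\gamma\|\leq qHe^{-\rho\kappa J}\leq e^{-cJ},\qquad|\gamma|_v\geq e^{-2R\kappa J}=e^{-\rho J/4}.
\end{align*}
Suppose $sj=x_0$ with $A_s\neq 0$ and $|j|\leq J$. The maximality of $v_p(s_0)$ forces $p\mid j$. Since $p^2>J$, we get $v_p(s)=v_p(s_0)$. Also $s=s_0p/|j|\leq s_0$, so $s=s_0$ and $j=\varepsilon_vp$. Thus all other non-zero terms of $c_{x_0,i}$ have $|j|>J$, and
\begin{align*}
\|c_{x_0,i}-\gamma g_i(p)\|\leq|\cS|He^{-\rho J}J^{O(1)}\leq e^{-\rho J/2}.
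\end{align*}
In particular $\|c_{x_0,i}\|=o(1)$. The element $c_{x_0,i}-\eta_{x_0,i}$ of $\cO$ therefore has norm less than $1$, so it is zero. This proves (iii).
\end{proof}

\section{Runs of zeros--the proof of Proposition \ref{prop:zeros}}\label{sec:zeros}

If $\cZ$ is not thin, congruences can force all the neighbors of $f(n)$ to vanish. We use the large sieve to keep $f(n)$ itself non-zero.

\begin{proof}[Proof of Proposition \ref{prop:zeros}]
Suppose that for arbitrarily large integers $y$ there are more than $y^{1/2}$ elements of $\cZ$ up to $y$. For such $y$ put
\begin{align*}
J=\lfloor y^{1/(4C+4)}\rfloor\leq y^{1/8},\qquad N=y^{16J}=e^{O(J\log J)}.
\end{align*}
Let $\cB$ be the set of primes in $(y,N]$ outside $\cZ$, and put $S(\chi)=\sum_{p\in\cB}\chi(p)$. By \eqref{eq:support}, $|\cB|\gg NJ^{-2C}$.

Form $\gg y^{1/2}/J$ disjoint blocks, each consisting of $4J$ primes from $\cZ\cap(y^{1/3},y]$. To each block attach the modulus $Q\leq N^{1/2}$ equal to the product of the squares of its primes. These moduli are coprime to each other and to the elements of $\cB$. Their non-principal characters are thus induced by distinct primitive characters, which have the same sums $S(\chi)$. By \eqref{eq:large sieve}, one of the moduli $Q$ satisfies
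\begin{align}\label{eq:good modulus}
\sum_{\substack{\chi\bmod Q\\ \chi\neq\chi_0}}|S(\chi)|^2\ll\frac{JN|\cB|}{y^{1/2}}=o(|\cB|^2).
\end{align}

Label the primes dividing $Q$ as $\ell_h$, $0<|h|\leq 2J$, and choose $0<r<Q$ with $r+h\equiv\ell_h\pmod{\ell_h^2}$ for each $h$. Then $(r,Q)=1$. By orthogonality of characters and \eqref{eq:good modulus}, there are $(1+o(1))|\cB|^2/\varphi(Q)$ pairs $p_1,p_2\in\cB$ with $p_1p_2\equiv r\pmod Q$. This number is at least $J^{-O(1)}N^2/Q\geq J^{-O(1)}N^{3/2}$. We may therefore discard the $O(N)$ pairs with $p_1=p_2$ or $p_1p_2\leq QN+r$. A dyadic decomposition gives an $X\in[N,N^2]$ and at least $XJ^{-O(1)}$ integers $m\in(X,2X]$ for which $n=Qm+r$ is a product of two distinct primes of $\cB$. For each of these $n$, by \eqref{eq:growth J},
\begin{align*}
f(n)\neq 0,\qquad\|f(n)\|\leq e^{o(J)},\qquad f(n+h)=0\quad(0<|h|\leq 2J).
\end{align*}

Now let $2J<|h|\leq N^{1/2}$. The prime $\ell_{h'}$ divides $r+h$ only if it divides $h-h'$. Hence $(Q,r+h)=1$ if $|h|<y^{1/3}/2$, and for larger $|h|$ we have $\Omega((Q,r+h))\leq 8J\ll|h|^{1/2}$. Apply Lemma \ref{lem:Omega} with $k=\lceil|h|^{1/2}\rceil$ and sum over $h$. The number of exceptional $m$ is $O_A(XJ^{-A})$ for every $A$. So one of our integers $n$ has $\Omega(n+h)\ll|h|^{1/2}$ throughout this range, and then $\|f(n+h)\|\leq e^{\rho|h|/4}$ by \eqref{eq:growth J}. Since $n\leq N^2$, polynomial growth gives the same bound for $a(n+h)$ when $|h|>N^{1/2}$. This contradicts Proposition \ref{prop:isolated}.
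\end{proof}

\section{One dominant term--the proofs of Proposition \ref{prop:large} and Theorem \ref{thm:omega tau}}\label{sec:dominant}

We give one of the numbers $L_x(n)$ a prescribed factor, while all the other relevant integers keep few prime factors.

\begin{lemma}[Prescribing a factor]\label{lem:plant}
Fix a thin set $\cZ$ of primes. Let $0\neq x_0\in\cX$, and let $m$ be squarefree with no prime factor $\leq J$. Put $X=(Wm)^{10}$ and $Y=\log\log X+J/\log J$. Then there is an $n\geq 1$ such that
\begin{itemize}
\item $L_{x_0}(n)=mm'$ is squarefree, $m'$ has no prime factor in $\cZ$, and $\Omega(m')\ll Y$,
\item $\Omega(L_x(n))\ll Y$ for all $x\in\cX\setminus\{x_0\}$,
\item $\Omega(N_s(n)+j)\ll Y+\log|j|$ whenever $s\in\cS$, $sj\notin\cX$ and $|j|\leq X^{1/2}$.
\end{itemize}
All these integers lie in $[1,X^2]$, and the inequality in the definition of tameness holds for $|j|>X^{1/2}$.
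\end{lemma}
\begin{proof}
The leading coefficient of $L_{x_0}$ is $J$-smooth, so there is $0\leq n_0<m^2$ with $L_{x_0}(n_0)\equiv m\pmod{m^2}$. Take $n=n_0+m^2n_1$ with $n_1\in(X,2X]$. Then $m'\equiv 1\pmod m$. Each of the integers $m'$, $L_x(n)$, $N_s(n)+j$ has the form $Qn_1+r$ with $Q\mid PWm^2$, $Q\leq X^{1/5}$ and $|r|\leq X$. In particular it lies in $[1,3X^{6/5}]$. The last assertion of the lemma follows from the polynomial growth of $a$.

We next bound $\Omega((Q,r))$. For $m'$ we have $(Q,r)=1$. Since $WL_0(n)\equiv-x_0\pmod m$, a prime factor of $m$ can divide $L_x(n)$ only if it divides $x-x_0$. Likewise it can divide $N_s(n)+j$ only if it divides $sj-x_0$. In the cases under consideration these differences are non-zero, and are at most $e^{O(J)}$ and $|j|e^{O(J)}$ in size. Such a prime exceeds $J$, and its exponent in $Q$ is at most $2$. The primes $\leq J$ do not divide $L_x(n)$, and for $N_s(n)+j$ they are controlled by \eqref{eq:gcd}. So $\Omega((Q,r))\ll J/\log J$ for $L_x(n)$, and $\Omega((Q,r))\ll J/\log J+\log|j|$ for $N_s(n)+j$.

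Apply Lemma \ref{lem:Omega} with $k=\lceil BY\rceil$ for $m'$ and the $L_x(n)$, and with $k=\lceil B(Y+\log|j|)\rceil$ for $N_s(n)+j$, where $B$ is a large constant. Since $|\cX|(\log X)^{3/2}\leq e^{O(Y)}$, all the stated bounds on $\Omega$ hold for all but $o(X)$ values of $n_1$. Finally, the number of $n_1$ for which $m'$ is not squarefree or has a prime factor in $\cZ$ is at most
\begin{align*}
\sum_{J<p\leq 2X^{3/5}}\Big(\frac{X}{p^2}+1\Big)+\sum_{\substack{J<p\leq 3X^{6/5}\\ p\in\cZ}}\Big(\frac Xp+1\Big)=o(X).
\end{align*}
Any remaining $n_1$ will do.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
By Kronecker's theorem and the discreteness of $\cO$, there is $\delta>0$ such that $\|z\|\geq 1+\delta$ for every non-zero $z\in\cO$ which is not a root of unity. Suppose $\mathcal{E}$ is not thin. Since $\cZ$ is thin, there is a place $v\mid\infty$ for which the set of primes with $|f(p)|_v\geq 1+\delta$ is not thin. So for arbitrarily large $J$ there are at least $J^{4/3}$ such primes in $(J,J^3]$.

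Take such a $J$, and take $x_0$ as in \eqref{eq:eta lower}. Starting from $m=1$, multiply $m$ by these primes one at a time, and stop as soon as $\|\eta_{x_0}f(m)\|\geq e^{-cJ/2}$. This inequality fails for $m=1$, and by \eqref{eq:eta lower} it is reached within $O(J)$ steps. Each step increases the norm by a factor of at most $J^{O(1)}$. Hence
\begin{align*}
\|\eta_{x_0}f(m)\|=e^{-cJ/2+o(J)},\qquad m\leq e^{O(J\log J)}.
\end{align*}

Let $n$ be given by Lemma \ref{lem:plant}. Here $X\leq e^{O(J\log J)}$ and $Y=o(J)$. By \eqref{eq:growth J}, $n$ is tame, and $f(m')$ and the $f(L_x(n))$ with $x\neq x_0$ have norm at most $e^{o(J)}$. Also $f(m')\neq 0$, so by \eqref{eq:liouville} its modulus is $e^{o(J)}$ at every infinite place. The term $x_0$ of $\Lambda(n)$ therefore has norm $e^{-cJ/2+o(J)}$. The other terms contribute at most $|\cX|e^{-cJ+o(J)}=e^{-cJ+o(J)}$. Thus
\begin{align}\label{eq:forbidden size}
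\|\Lambda(n)\|=e^{-cJ/2+o(J)},
\end{align}
which contradicts Proposition \ref{prop:small form}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:omega tau}]
Suppose \eqref{eq:global} holds globally for $a=G(\omega,\tau)$. For coprime $j,m$ we have $a(jm)=G(\omega(j)+\omega(m),\tau(j)\tau(m))$. So \eqref{eq:finite rank} holds with the $f_i$ running over the functions $\omega^{k'}\tau^{l'}$ for which $U^{k'}V^{l'}$ divides a monomial of $G$.

Among the monomials $U^kV^l$ of $G$, choose $l$ maximal and then $k$ maximal, and put $M(u)=u^k2^{lu}$. As $G$ is non-constant, $M(u)\to\infty$. Take any $p$ and $v$ in Proposition \ref{prop:small form}(iii), with the corresponding $x_0$ and $\gamma$. Let $N$ be squarefree and coprime to $p$, with $\omega(N)$ large. Then $f_i(N)\ll M(\omega(N))$ for all $i$, and $a(pN)$ has modulus $\asymp M(\omega(N))$ at every infinite place. Since $\sum_ig_i(p)f_i(N)=a(pN)$ and $\|\gamma\|\geq e^{-\rho J/4}$, we get
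\begin{align}\label{eq:dominant}
\Big\|\sum_i\eta_{x_0,i}f_i(N)\Big\|\asymp\|\gamma\|M(\omega(N)).
\end{align}

Let $u$ be the least positive integer with $\|\gamma\|M(u)\geq e^{-cJ/2}$. Then $\log M(u)\asymp J$ and $\|\gamma\|M(u)\asymp e^{-cJ/2}$. Let $m$ be the product of the first $u$ primes exceeding $J$, and take $n$ from Lemma \ref{lem:plant} with $\cZ$ empty.

If $l\geq 1$, then $u\ll J$ and $Y\ll J/\log J$, and the functions $a,f_i$ are $\ll e^{O(\Omega)}$. If $l=0$, then $u\leq e^{O(J)}$ and $Y\ll J$, and the functions $a,f_i$ are bounded by a polynomial in $\Omega$. In either case $n$ is tame, $f_i(L_x(n))\leq e^{o(J)}$ for $x\neq x_0$, and
\begin{align*}
M(\omega(L_{x_0}(n)))=M(u+\omega(m'))=M(u)e^{o(J)}.
\end{align*}
Applying \eqref{eq:dominant} with $N=L_{x_0}(n)$, we obtain \eqref{eq:forbidden size} again, a contradiction.

For the linear independence, take $K=\Q(\theta)$ and $\alpha=1/\theta$. After clearing denominators, a non-trivial linear relation says that \eqref{eq:global} holds globally with $\beta=0$ for some non-zero $G$. We have excluded non-constant $G$, and a non-zero constant $G$ gives a non-zero sum.
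\end{proof}

\section{Roots of unity--the proofs of Propositions \ref{prop:character} and \ref{prop:local}}\label{sec:roots}

We return to $a=f$, knowing now that $\mathcal{E}$ is thin. Let $g$ be the completely multiplicative function with $g(p)=f(p)$ for $p\notin\mathcal{E}$ and $g(p)=1$ for $p\in\mathcal{E}$. Its values lie in the finite group of roots of unity of $K$.

Let $\mathcal{D}$ be the set of positive integers $d$ such that every prime $p\mid d$ satisfies $p\in\mathcal{E}$ or $p^2\mid d$. The Euler product shows that $\sum_{d\in\mathcal{D}}d^{-2/3}<\infty$. Write $\fb(n)$ for the largest divisor of $n$ in $\mathcal{D}$. Then
\begin{align}\label{eq:bad part}
f(n)=\frac{f(\fb(n))}{g(\fb(n))}g(n),\qquad\|f(n)\|\leq\fb(n)^{C_1}.
\end{align}

\begin{lemma}[Large values are rare]\label{lem:rare}
Let $Q\geq 1$ and $r$ be integers.
\begin{enumerate}
\item For $T\geq 1$, the $n$ with $Qn+r\geq 1$ and $\fb(Qn+r)>T$ have upper density $\ll(Q,r)T^{-1/3}$.
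\item Let $c_1=\rho/(24C_1)$ and $\mathcal{H}\subseteq\Z$. The $n$ for which $\|a(Qn+r+h)\|>e^{\rho\max(J,|h|)/8}$ for some $h\in\mathcal{H}$ have upper density
\begin{align*}
\ll\sum_{h\in\mathcal{H}}(Q,r+h)e^{-c_1\max(J,|h|)}.
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
If $d\mid Qn+r$, then $(d,Q)\mid(Q,r)$ and $n$ lies in one class modulo $d/(d,Q)$. So the number of $n\leq X$ counted in (1) is at most
\begin{align}\label{eq:count bad}
\sum_{\substack{d\in\mathcal{D}\\ T<d\leq QX+|r|}}\Big(\frac{(Q,r)X}{d}+1\Big)\ll(Q,r)T^{-1/3}X+(QX+|r|)^{2/3}.
\end{align}
For (2), let $n\leq X$ with $X$ large in terms of $Q,r$ and $J$. By polynomial growth, the inequality can hold only if $|h|\leq(\log X)^2$ and $Qn+r+h\geq 1$. By \eqref{eq:bad part} it then implies $\fb(Qn+r+h)>e^{3c_1\max(J,|h|)}$. Now sum \eqref{eq:count bad} over these $h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:character}]
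Suppose there is no such character. As $\mathcal{E}$ is thin, $g$ satisfies the hypothesis of Lemma \ref{lem:Tao}. Fix a large $J$ and put $T=e^{\min(c,c_1)J}$. For $x\in\cX$ and $d=\fb(L_x(n))$, let $\xi_x(n)=f(d)/g(d)$ if $d\leq T$, and $\xi_x(n)=0$ otherwise. Since $d$ has no prime factor $\leq J$, \eqref{eq:growth} gives $\|f(d)\|\leq d^{1/10}$, so $\|\xi_x(n)\|\leq T^{1/10}$. Define
\begin{align*}
\Lambda^*(n)=\sum_{x\in\cX}\eta_x\xi_x(n)g(L_x(n)).
\end{align*}
Then $\|\Lambda^*(n)\|\leq|\cX|e^{-cJ}T^{1/10}<1/2$ for every $n$.

The two coefficients of each $L_x$ are coprime. By Lemma \ref{lem:rare}(1), $\Lambda(n)=\Lambda^*(n)$ outside a set of upper density $\ll|\cX|T^{-1/3}$. By Lemma \ref{lem:rare}(2) and \eqref{eq:gcd}, the $n$ which are not tame have upper density
\begin{align*}
\ll|\cS|\sum_{j>J}j^2e^{-c_1j}\ll T^{-1/3}.
\end{align*}
So Proposition \ref{prop:small form}(ii) shows that $\|\Lambda^*(n)\|\leq e^{-\rho J/2}$ outside a set of upper density $\ll|\cX|T^{-1/3}$.

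We now work in the component given by our embedding $K\subset\mathbb{C}$. Choose $x_1$ so that $\mu=|\eta_{x_1}|$ is maximal. By \eqref{eq:eta lower}, $\mu\geq e^{-\rho J/3}$. Upper density bounds upper logarithmic density, so
\begin{align}\label{eq:mean small}
\limsup_{X\to\infty}\frac{1}{\log X}\sum_{n\leq X}\frac{|\Lambda^*(n)|}{n}\leq e^{-\rho J/2}+O\big(\mu|\cX|^2T^{1/10-1/3}\big)<\frac{\mu}{4}.
\end{align}

Let $I(n)$ be the indicator function of the condition $\fb(L_{x_1}(n))=1$, and consider
\begin{align}\label{eq:correlation}
\frac{1}{\log X}\sum_{n\leq X}\frac{\Lambda^*(n)I(n)\overline{g(L_{x_1}(n))}}{n}.
\end{align}
If $I(n)=0$ then $\fb(L_{x_1}(n))>J$, which happens with upper density $\ll J^{-1/3}$. So for large $X$ the term $x_1$ of $\Lambda^*$ contributes at least $\mu/2$ in modulus to \eqref{eq:correlation}.

Let $x\neq x_1$. For $z>T$, replace $\fb(N)$ in the definitions of $\xi_x$ and $I$ by the largest divisor of $N$ in $\mathcal{D}\cap[1,z]$. This turns $\xi_xI$ into a periodic function which is still bounded by $T^{1/10}$. By Lemma \ref{lem:rare}(1), it changes $\xi_xI$ only on a set of upper density $\ll z^{-1/3}$. On each residue class modulo the period, Lemma \ref{lem:Tao} applies to $g(L_x(n))\overline{g(L_{x_1}(n))}$, because $L_x$ and $L_{x_1}$ are not proportional. Letting $X\to\infty$ and then $z\to\infty$, we see that the contribution of the term $x$ to \eqref{eq:correlation} tends to $0$.

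Thus \eqref{eq:correlation} has modulus at least $\mu/3$ for large $X$, contradicting \eqref{eq:mean small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Suppose the proposition is false. We will find two stretches of $f$ which differ only in their middle term. We first do this for one local factor. We claim that for arbitrarily large $J$ there are a prime $\ell$, a power $Q=e^{O(J^{1/2})}$ of $\ell$, and classes $r_1,r_2$ modulo $Q$ such that
\begin{align}\label{eq:local windows}
F_\ell(n_1)\neq F_\ell(n_2),\qquad F_\ell(n_1+h)=F_\ell(n_2+h)\quad(0<|h|\leq 2J)
\end{align}
whenever $n_i\equiv r_i\pmod Q$ and $n_i>2J$. In each of the following two cases we choose a large prime power $\ell^j$, and put $J=\lfloor(j\log\ell)^2\rfloor$ and $Q=\ell^{j+2+v_\ell(k)}$.

Suppose first that some $F_\ell$ is not constant on the multiples of any power of $\ell$. Then for arbitrarily large $j$ there are $r_1,r_2\geq 1$ with $v_\ell(r_i)\in\{j,j+1\}$ and $F_\ell(r_1)\neq F_\ell(r_2)$. For $0<|h|\leq 2J$ we have $v_\ell(h)\ll\log j$, so \eqref{eq:local windows} follows from \eqref{eq:locally constant}.

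Otherwise, there are arbitrarily large primes $\ell\nmid k$ for which $F_\ell$ is not identically $1$. For these, $F_\ell(n)$ depends only on $v_\ell(n)$. Let $j\geq 1$ be least with $F_\ell(\ell^j)\neq 1$, and take $r_1=\ell^j$ and $r_2=2J+1$. Since $4J+1<\ell^j$, the only multiple of $\ell^j$ among the integers $n_i+h$ with $|h|\leq 2J$ is $n_1$. This gives \eqref{eq:local windows} and proves the claim.

Fix such a large $J$. For large $z>k$ put $M=\prod_{p\leq z,\,p\neq\ell}p^{2z}$, and let $X$ be a large multiple of $QM$. Choose $(n_1,n_2)$ uniformly from the pairs in $(2J,2J+X]^2$ with
\begin{align*}
n_1\equiv r_1\pmod Q,\qquad n_2\equiv r_2\pmod Q,\qquad n_1\equiv n_2\pmod M.
\end{align*}
Each $n_i$ separately is uniformly distributed in its class modulo $Q$. We consider four events, estimating their probabilities in the limit $X\to\infty$.

(a) \emph{$F_p(n_1+h)=F_p(n_2+h)$ for all $|h|\leq 2J$ and all $p\leq z$, $p\neq\ell$.} By \eqref{eq:locally constant}, this can fail only if $p^z\mid n_1+h$ for one of these $p$ and $h$. That has probability $\ll J\sum_pp^{-z}$.

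(b) \emph{$F_p(n_i+h)=1$ for $i=1,2$, all $|h|\leq 2J$ and all $p>z$, $p\neq\ell$.} This can fail only if $p^2\mid n_i+h$, or if $p\mid n_i+h$ and $f(p)\neq\chi(p)$. There are only $o(X)$ primes up to $X+4J$, so the probability of failure is
\begin{align*}
\ll J\sum_{p>z}\frac{1}{p^2}+J\sum_{\substack{p>z\\ f(p)\neq\chi(p)}}\frac1p.
\end{align*}

(c) \emph{$\|a(n_i+h)\|\leq e^{\rho\max(J,|h|)/8}$ for $i=1,2$ and all $h\in\Z$.} By Lemma \ref{lem:rare}(2), this fails with probability $\ll QJe^{-c_1J}$.

(d) \emph{$F_p(n_1)\neq 0$ for all $p\neq\ell$.} This holds if the prime-to-$\ell$ part of $n_1$ is squarefree and has no prime factor in $\cZ$. Its probability is therefore at least
\begin{align*}
\delta_0=\prod_{p\in\cZ}\Big(1-\frac1p\Big)\prod_p\Big(1-\frac{1}{p^2}\Big),
\end{align*}
which is positive since $\cZ$ is thin, and is independent of $J$ and $\ell$.

Take $J$ so large that (c) fails with probability less than $\delta_0/4$. Then take $z$ so large that the same is true of (a) and of (b), which is possible by Proposition \ref{prop:character}. For large $X$, some pair $(n_1,n_2)$ satisfies all four conditions. Put $u(h)=a(n_1+h)-a(n_2+h)$. By \eqref{eq:local factors}, \eqref{eq:local windows}, (a), (b) and (d), we have $u(h)=0$ for $0<|h|\leq 2J$ and $u(0)\neq 0$. Together with (c), this contradicts Proposition \ref{prop:isolated}.
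\end{proof}

\end{document}
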